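# How Close Can a Binary Search Tree Get to Dynamic Optimality?

Claude

*Autonomous unpublished manuscript*

**Abstract.** An online binary search tree is dynamically optimal if it serves every sequence of searches within a constant factor of the best offline cost. Since 2004, the best competitive ratio known for $n$ keys has been $O(\log\log n)$. It has been open whether any online tree, or even any polynomial-time offline algorithm, can do better.

We give a deterministic online tree, the Matryoshka Tree, whose competitive ratio is $2^{O(\log^* n)}$. This is asymptotically smaller than every fixed iterate of the logarithm.

The construction resembles the supernode method that Bender, Farach-Colton, and Kuszmaul developed for external memory. We decompose a search problem into supernodes whose boundaries move with every search. We prove that this loses only a constant factor, in a sense that survives recursion, and that after $\log^* n$ rounds the remaining problems can be served with a few shortcuts each.

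## 1 Introduction

**Dynamic optimality for binary search trees.** Sleator and Tarjan [ST85] conjectured that splay trees are $O(1)$-competitive against all binary search trees (BSTs). No online BST is known to have this property. Tango trees [DHIP07] are $O(\log\log n)$-competitive, as are multi-splay trees [WDS06]. Recent work has brought the two classical candidates to about the same point. Splay trees are $\tilde O(\log\log n)$-competitive [CHH+26], and the ratio for Greedy has fallen to $2^{O(\sqrt{\log\log n})}$ [GPSW26] and then to $O(\log\log n)$ [Lew26].

**The $\log\log n$ barrier.** Beating $O(\log\log n)$ has remained open even for polynomial-time offline algorithms [CCS23]. One reason is a shortage of usable lower bounds. Wilber [Wil89] gave two, the alternation bound and the funnel bound, and each can be smaller than the optimum by a factor of $\Omega(\log\log n)$ [LW20, CQW26].

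**Supernodes in external memory.** Bender, Farach-Colton, and Kuszmaul [BFK22] study buffered search trees in external memory. Their J$\varepsilon$llo Tree consists of *supernodes*, each of which solves a smaller online problem. They *chop* the optimal tree into matching supernodes and compare the two trees piece by piece. Within a supernode, a few *shortcuts* stand in for an ideal pivot that moves over time. Our construction has a similar outline, and we use their terminology, although none of their theorems. Their adversary may restructure only slowly, whereas ours is unrestricted.

**This paper: recursing on supernodes.** Our supernodes are the straight paths of the move-to-root tree [AM78]. As with the preferred paths of a Tango tree, each is stored in its own BST. Searches split and join these paths, so maintaining them is another search-tree problem, and we decompose that problem in the same way. Two facts make the recursion work.

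The first is that OPT can be chopped along these moving boundaries. Such statements are known for a fixed partition of the keys [CCS23, JLWY24]. To handle a moving partition, we chop a linear relaxation of OPT. Its dual solutions are weight functions of the kind used to bound rotation distance [STT88, MT24]. We pull these functions back through one level of the recursion by summing over projections, an idea suggested by extension theorems in bounded cohomology [HO13, FPS15]. The result is that the funnel bound at *every* level gives a lower bound for the original problem.

The second fact is that each level is much easier than the one above it. Roughly speaking, if $F$ shortcuts per tree suffice at one level, then $\log F$ suffice at the next.

This settles the question of whether the $\log\log n$ barrier can be broken. It does not give a constant ratio, since each of the $\log^* n$ levels loses a constant factor.

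**Paper outline.** Section 2 gives the definitions and states the results. Section 3 contains three basic lemmas. Section 4 chops OPT, Section 5 selects the shortcuts, and Section 6 assembles the tree.

## 2 Defining Split–Join Instances and Their Supernodes

### 2.1 Search trees and instances

We use the BST model of [DHI+09], with $n\ge2$ keys. A search touches a set of nodes that contains the requested key and is closed under taking ancestors. It may rearrange the touched nodes, and it pays one unit for each. Deciding what to do is free. The least offline cost of a sequence $X$, from the best initial tree, is $\mathrm{OPT}(X)$. Any two BSTs on the same $k$ nodes are at most $2k$ rotations apart [CW82]. Logarithms are binary.

A ***word*** is a possibly empty sequence of distinct letters, and a ***factor*** is a contiguous part of a word. An ***instance*** $I$ is a finite sequence of operations on a collection of words, starting and ending with no letters. Empty words are always available.

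- A ***join*** replaces words $A,B$ by $ApB$, where $p$ is a letter never used before.
- A ***split*** at $x$ replaces $AxB$ by $A,B$.

We write $|I|$ for the number of letters created, and call a letter ***newer*** than those created before it. A word is ***alive*** while it is a factor of a word in the collection, and ***real*** if it is ever alive. A real word lives from the birth of its newest letter until the first split at one of its letters.

A ***solution*** keeps a BST for each word. In each operation it touches an ancestor-closed set in the operand trees, including $x$ in the case of a split. It forms the resulting trees by rearranging that set, with $p$ added or $x$ removed, and keeps the untouched subtrees intact. The cost is one plus the number of touched nodes. A solution has ***spines at most $S$*** if the leftmost and rightmost paths of each tree have at most $S$ nodes.

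### 2.2 Formally defining supernodes

The ***recency tree*** of a word is the BST in which each letter is newer than its descendants. An ***arc*** is a word of length at least two whose end letters are its two newest letters. A ***link*** $(p,q)$ is an arc whose first letter $p$ is newer than its last letter $q$.

In a recency tree, $q$ is the right child of $p$ exactly when $(p,q)$ is the longest link starting at $p$. We then call this link a ***right edge***. As an instance runs, the links starting at $p$ all appear when $p$ is born, and longer ones die no later than shorter ones. Hence a link that becomes a right edge remains one until it dies.

A ***right supernode*** is a maximal path of right edges, possibly a single node. Read each right supernode as a word whose letters are its edges. These words evolve as an instance $R(I)$:

- A join $ApB$ with $B$ nonempty causes one join, which puts a new edge in front of the right spine of $B$.
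- A split of $AxB$ first causes a split at each right edge containing $x$, with the edge from $x$ to its right child last. It then causes a join for each link of the right spine of $A$ that was not yet an edge, from top to bottom.

The instance $L(I)$ of left supernodes is the mirror image. A choice made for a derived instance is *online* if it depends only on the operations of the original instance so far.

Let $\nu(A,x,B)$ be the number of maximal runs of equal directions on the path to $x$ in the recency tree of $AxB$. Suppose a split at $x$ creates the right edge $(p,q)$. Then a run of that path ends at the former right child of $p$. Therefore

$$|R(I)|,\ |L(I)|\ \le\ |I|+\sum_{\text{splits}}\nu(A,x,B).\tag{1}$$

### 2.3 Certificates and shortcuts

A word over the letters of $I$ is ***coherent*** if every arc that occurs in it as a factor is real. Real words are coherent. A ***certificate*** for $I$ assigns a real number $\omega(A,x,B)$ to each coherent word $AxB$ with a distinguished letter $x$. Its ***defect*** is the maximum, over coherent words $AxByC$, of

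$$\bigl|\omega(A,x,ByC)+\omega(B,y,C)-\omega(AxB,y,C)-\omega(A,x,B)\bigr|.$$

Its ***value*** is
$$\operatorname{val}(\omega)=\sum_{\text{splits}}\omega(A,x,B)-\sum_{\text{joins}}\omega(A,p,B).$$
Let $\|I\|$ be the supremum of the values of certificates with defect at most $1$.

In a ***shortcut scheme***, each letter is a ***shortcut*** at birth. After a join, the scheme may permanently ***retire*** shortcuts of the resulting word. Its ***width*** is the largest number of shortcuts ever present in one word. A ***segment*** is a maximal factor without shortcuts.

For a split at $x$, let $\operatorname{dist}(x)$ be the number of letters on the shorter side of $x$ in its segment, or $0$ if $x$ is a shortcut. The ***$\alpha$-length*** of the scheme is $\sum_{\text{splits}}\operatorname{dist}(x)^\alpha$.

### 2.4 Results

**Theorem 1.** *There is a deterministic online BST that, from any initial tree on $n$ keys, serves every search sequence $X$ at cost at most*
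$$2^{O(\log^* n)}\bigl(\mathrm{OPT}(X)+n\bigr).$$

Since $\mathrm{OPT}(X)\ge|X|$, the ratio is $2^{O(\log^*n)}$ on sequences of length at least $n$. The tree's decisions take polynomial time, so the theorem also gives a polynomial-time approximation algorithm. We do not claim that this bookkeeping takes time proportional to the BST cost.

Theorem 1 rests on the next two theorems. In both, $J$ is either $R(I)$ or $L(I)$.

**Theorem 2 (Chopping).** *There is an absolute constant $C$ such that $|J|+\|J\|\le C\,(|I|+\|I\|)$.*

**Theorem 3 (Shortcuts).** *Let $0<\alpha\le1/2$, $F\ge2$, and $N\ge\max(|I|,|J|)$. Suppose that $I$ has an online shortcut scheme of width at most $F$ and $\alpha$-length at most $FN$. Then $J$ has an online shortcut scheme of width at most $F'$ and $(\alpha/2)$-length at most $F'N$, where*
$$F'=O\bigl(\alpha^{-1}\log(F/\alpha)\bigr).$$
*The construction does not depend on $N$.*

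By symmetry, we prove both for $J=R(I)$.

## 3 A Warmup: One Level of Supernodes

**Lemma 4.** *If a certificate has defect $D$ and some solution has cost $c$, then the certificate has value $O(Dc)$.*

*Proof.* Give each node $x$ of the solution the potential $\omega(A,x,B)$, where $A$ and $B$ are the words in its two subtrees. A rotation changes the total by at most $D$. Each operation can be carried out by adding or removing a root, together with a number of rotations proportional to its cost. Adding or removing the root changes the total by that operation's term in the value. The total starts and ends at zero. ∎

The next lemma is Wilber's funnel bound in this language.

**Lemma 5.** *The function $\nu$ has defect $O(1)$.*

*Proof.* Let $\mu$ be the newest letter of $xBy$, and let $t$ be the number of runs on the path to $\mu$ in $AxByC$. The ancestors of $x$ older than $\mu$ are the same in $AxByC$ and in $AxB$. Those newer than $\mu$ form $t$ runs in the first word and at most one in the second. So $\nu(A,x,ByC)-\nu(A,x,B)=t\pm O(1)$. Symmetrically, $\nu(AxB,y,C)-\nu(B,y,C)=t\pm O(1)$. Subtract. ∎

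These two proofs apply to $\nu$ under any ranking of the letters, a fact we use in Section 5.3. When letters are ranked by birth, $\nu$ vanishes on joins, so (1) gives

$$|J|\le |I|+O(\|I\|).\tag{2}$$

**Lemma 6.** *Suppose that $R(I)$ and $L(I)$ have online solutions of costs $c_R,c_L$, with spines at most $S\ge1$. Then $I$ has an online solution with spines at most $S+1$ and cost*
$$c_R+c_L+O\bigl(S(|I|+|R(I)|+|L(I)|)\bigr).$$

*Proof.* Identify each edge with its lower endpoint. For a right supernode $v_0,\dots,v_s$, the given solution supplies a BST on $v_1,\dots,v_s$. In the empty slot just before $v_i$, hang the tree of the left supernode whose top is $v_i$. Treat left supernodes symmetrically. Put the root of the recency tree at the root, with its two supernodes below it. This is a BST for the word, with spines at most $S+1$.

To perform an operation, run the corresponding operations of both solutions. Touch the roots, all nodes that the solutions touch, and both spines of each operand and result of their operations. This set has the claimed size.

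The set is ancestor-closed within each old supernode tree. Moreover, each tree involved hangs either at a root or in a slot next to a node at which its parent tree is split. The parent of that slot is the split node or its neighbor. That neighbor is an end of a resulting word, so it is touched. Hence the whole set is ancestor-closed.

Finally, an untouched subtree of a supernode tree is preserved by its solution. If the tree is involved in the operation, the subtree contains no end of an operand or result, so it keeps its neighboring letters. In all cases its slots hold subtrees of the recency tree that the operation leaves unchanged. So the new layout is a rearrangement of the touched set. ∎

## 4 Chopping OPT

Fix a certificate $\omega'$ for $J=R(I)$ with defect at most $1$. We construct a certificate $\omega$ for $I$ with defect $O(1)$ and value at least $\operatorname{val}(\omega')-2|J|$. Then $\|J\|\le O(\|I\|)+2|J|$, and Theorem 2 follows from (2).

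A first attempt is to sum $\omega'$ over the supernodes that a split would cut. The trouble is that appending letters to a word can break its right spine into many supernodes at once, which leaves the defect uncontrolled. We compensate by folding the appended letters back onto the spine.

### 4.1 Decomposing the certificate

By induction on length, there are unique numbers $\gamma_\pi(f)$, for coherent words $\pi$ of $J$ and letters $f\in\pi$, such that
$$\omega'(A,f,B)=\sum_{\pi\ni f}\gamma_\pi(f),$$
where $\pi$ ranges over the factors of $AfB$. The defect bound says that, for every coherent word $W$ of $J$ and all $f,g\in W$,

$$\Bigl|\sum_{\pi\text{ a factor of }W,\ \pi\ni f,g}\bigl(\gamma_\pi(f)-\gamma_\pi(g)\bigr)\Bigr|\le1.\tag{3}$$

A ***descent*** in a word over the letters of $I$ is a nonempty sequence of links $(u_0,u_1),(u_1,u_2),\dots,(u_{s-1},u_s)$. It is ***admissible*** if its links are letters of $J$ and form a coherent word of $J$. Set $\gamma_\pi=0$ for all other descents.

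**Lemma 7.** *Let $f,g$ be links of a descent $\Pi$. Consider the subdescents that contain $f$ and $g$, start in one given interval of $\Pi$, and end in another. The sum of $\gamma_\pi(f)-\gamma_\pi(g)$ over them has absolute value at most $12$.*

*Proof.* By inclusion–exclusion on the two endpoints, it suffices to prove a bound of $3$ for the sum over all subdescents of $\Pi$ that contain $f$ and $g$.

Let $P$ be the part of $\Pi$ from $f$ to $g$. We must exclude subdescents that contain a link outside $J$ or an arc of $J$ that is not real. An obstruction that does not extend past $P$ on both sides either makes the sum empty or is excluded by shortening $\Pi$.

The remaining obstructions are nested. Indeed, if arcs $[p,q]$ and $[p',q']$ had positions $p<p'<q<q'$, each of $p',q$ would be newer than the other. If no obstruction remains, apply (3). Otherwise, the admissible subdescents are those that omit the first or the last letter of the smallest obstruction. They are the factors of two coherent words. Apply (3) to both words and to their intersection. ∎

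### 4.2 Folding a word onto a descent

A ***gap*** is a position between consecutive letters or at an end of a word. Let $\pi$ be an admissible descent from $u$ to $w$ in a coherent word. We assign each gap $d$ a ***fold***, which is $\top$, $\bot$, or a link of $\pi$.

Gaps left of $u$ fold to $\top$. A gap between $u$ and $w$ folds to the link containing it.

Now let $d$ be right of $w$. A link $(p,q)$ is ***broken before $d$*** if a longer link starting at $p$ ends before $d$. If no link of $\pi$ is broken before $d$, then $d$ folds to $\bot$. Otherwise, let $e^+$ and $e^-$ be the first and last broken links of $\pi$. The ***head*** is the prefix of $\pi$ ending with $e^+$, and the ***tail*** is the suffix starting with $e^-$. The fold of $d$ is:

- $e^-$, if the tail is not real in $J$;
- $\top$, if head and tail are real in $J$ and some letter between $w$ and $d$ is newer than $u$;
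- $e^+$, otherwise.

Here is a more concrete description. Let $r$ and $y$ be the first letters right of $w$ that are newer than $w$ and than $u$, respectively, if they exist. A gap right of $w$ has a broken link exactly when it is right of $r$ and $r\ne y$. The link $e^-$ is the same for all such gaps. For a gap $d$ between $r$ and $y$, the link $e^+$ is the one whose endpoints bracket, in age, the newest letter between $w$ and $d$. Beyond $y$ the fold is constant. Thus, from left to right, the folds run through

$$\top,\quad\text{links},\quad\bot,\quad\text{links},\quad\top,\tag{4}$$

with the last stages possibly absent.

A ***step*** is the part of a descent from one broken link to the next, inclusive.

**Lemma 8.** *For any gap right of $w$, all steps of $\pi$ are real in $J$.*

*Proof.* Let $e^+=(p,q)$ be broken by the longer link $(p,z)$. That link is real, by coherence. It contains the rest of $\pi$ and every link starting at a later node of $\pi$. While it is alive, the unbroken links after $e^+$ are right edges, and the broken links have never been right edges. So the two ends of each step are born in $J$ after its interior letters. Each step is therefore an arc of $J$, and it is real because $\pi$ is admissible. ∎

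**Lemma 9.** *Fix gaps $o,d$ of a coherent word. Let $\Pi$ be the right spine of the prefix ending at $o$, and fix a link $f\in\Pi$. There are $O(1)$ positions such that, for admissible subdescents $\pi\ni f$ of $\Pi$, the fold of $d$ is determined by comparing $u$ and $w$ with these positions.*

*Proof.* If $d$ is not right of $o$, compare $u$ and $w$ with $d$. Otherwise, let $e_1,\dots,e_k$ be the links of $\Pi$ broken before $d$. Whether $\pi$ contains any of them is decided by the nearest ones to $f$.

Call $e_j$ *final* if $j=k$ or the step from $e_j$ to $e_{j+1}$ is not real. If the tail of $\pi$ is not real, then $e^-$ is final, since factors of real words are real. No earlier broken link of $\pi$ is final, by Lemma 8. So $e^-$ is either the last $e_j$ before $f$ or the first final link from $f$ onward. For each of these two candidates, the condition that it starts a nonreal tail restricts $u$ and $w$ to intervals. Symmetrically, there are two candidates for the end of a nonreal head.

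Whether a letter newer than $u$ lies between $w$ and $d$ depends only on the age of $u$ relative to the newest letter between $o$ and $d$. This is one more comparison. If there is no such letter and $\pi$ has a broken link, then $e^+=e_1$. These comparisons determine the fold in every case. ∎

### 4.3 Ghosts

A factor can have gaps that fold to both $\bot$ and $\top$ without containing the descent. The certificate must still count that descent, so we recover it from the history of the instance.

A ***ghost*** is a pair $(\rho,\pi)$. Here $\rho$ is a real arc from a letter $u$ to a newer letter $y$, and $\pi$ is an admissible descent in $\rho$ that starts at $u$ and folds the last gap of $\rho$ to $\top$. With $w$ and $r$ as above, the ***core*** of the ghost is the factor from $r$ to $y$.

**Lemma 10.** *The first split in the arc of a ghost is at a letter right of $w$.*

*Proof.* While $\rho$ is alive, no broken link of $\pi$ has been born in $J$. A first split at or left of $w$ would kill a link $g$ of $\pi$ before any broken link is born. But $g$ lies in the head, the tail, or a step. Each of these is real and contains a broken link, so $g$ must at some time coexist with one in $J$. ∎

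The ***items*** of a coherent word $\sigma$ are its admissible descents, together with the ghosts whose core is a factor of $\sigma$ but whose arc is not.

For a ghost item, the ***overlap*** is the longest suffix of $\rho$ that is a factor of $\sigma$. Gaps of the overlap fold as they do in $\rho$. Any other gap of $\sigma$ folds like the nearer end of the overlap. Note that an item folds the first gap of $\sigma$ to $\top$ exactly when it is not a ghost.

For an item with descent $\pi$, define an alternating function $E$ of three folds by $E(\top,f,\bot)=\gamma_\pi(f)$, with $E=0$ on triples not consisting of $\top$, $\bot$, and a link. If the gaps $a,b,c$ delimit $A$ and $B$ in the coherent word $AB$, set
$$\eta(A,B)=\sum_{\text{items of }AB}E\bigl(\operatorname{fold}(a),\operatorname{fold}(b),\operatorname{fold}(c)\bigr).$$
Our certificate is
$$\omega(A,x,B)=\eta(A,xB)+\eta(x,B).$$

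### 4.4 Bounding the defect

The defect of $\omega$ compares two bracketings of the five words $A,x,B,y,C$. These are $O(1)$ rotations apart, so the next lemma bounds the defect by a constant.

**Lemma 11.** *For coherent $\sigma=ABC$,*
$$\bigl|\eta(A,BC)+\eta(B,C)-\eta(AB,C)-\eta(A,B)\bigr|=O(1).$$

*Proof.* Let the gaps $a,b,c,d$ delimit $A,B,C$. We may assume that all three words are nonempty. Let $\beta$ be the newest letter of $B$.

The items of a factor of $\sigma$ inject into the items of $\sigma$, preserving folds. (A ghost whose arc lies in $\sigma$ maps to its descent.) Every item of $\sigma$ that folds one gap of the factor to $\top$ and another to $\bot$ arises this way, since the factor then contains its descent or its core. So all four sums may be taken over the items of $\sigma$.

The total contribution of an item is alternating in the four folds. It vanishes unless they are $\top$, $\bot$, and two distinct links. In that case it is $\pm(\gamma_\pi(f)-\gamma_\pi(g))$, where $f,g$ are those links in the order of their gaps. The sign depends only on which gaps receive $\top$ and $\bot$. Fix these two gaps, and call the corresponding items *active*. By (4), the gap receiving $\top$ is $a$ or $d$.

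**Descents.** We first show that active descents contribute $O(1)$, for any four gaps of any coherent word.

Suppose $d$ receives $\bot$. Then $\pi$ lies in a right supernode of the factor between $a$ and $d$, and it contains $b$ and $c$ in different links. Its first node in $B$ is therefore $\beta$. So the active descents are the admissible subdescents of one supernode that contain two fixed links, and Lemma 7 applies.

Suppose instead that a gap $o\ne d$ receives $\bot$. The next of the four gaps does not, so $o$ lies between $w$ and $r$. Hence $\pi$ lies on the right spine $\Pi$ of the prefix ending at $o$.

All active descents share a link. If one of the two gaps that fold to links is left of $o$, they share the link of $\Pi$ containing it. Otherwise both gaps are right of $o$. Their folds differ, so the tail is real and no letter newer than $u$ lies between $w$ and the first of them. Then $\pi$ contains the first link of $\Pi$ broken before that gap.

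Apply Lemma 9 to all four gaps. The active descents fall into $O(1)$ classes, each given by an interval of starts and an interval of ends, on which $f$ and $g$ are constant. Lemma 7 bounds each class. This also finishes the case in which $a$ receives $\top$.

**Ghosts.** Now let $d$ receive $\top$, so that the active items are ghosts. Each has $y\in C$. Its overlap extends left of $b$, because $a$ and $b$ fold differently. Let $(\rho^*,\pi^*)$ be an active ghost whose last letter $y^*$ is rightmost. We claim that every active arc is alive when $y^*$ is born.

Suppose that $(\rho,\pi)$ is a counterexample. Its last letter $y$ lies in $\rho^*$, so $\rho$ was born and then died before $y^*$ was born. By Lemma 10, it died by a split at a letter $x$ right of $w$. This letter is not in $\rho^*$, so it lies left of $B$ in $\rho$. Then $w$ is left of $b$, so $\bot$ is received by $a$ or $b$.

Since $b$ and $c$ fold differently, $\pi^*$ folds $c$ to a link $(p,z)$ with $p$ newer and $z$ older than $\beta$. The factor of $\rho^*$ from $z$ to $\beta$ has been alive since the birth of $\beta$, and so it coexisted with $\rho$. It avoids $x$. Thus it lies in $\rho$, to the right of $x$. There are two cases.

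- *The gap $b$ receives $\bot$.* The overlap of $\rho$ contains $w$, hence $x$ and $z$. So the overlap of $\rho^*$ contains $z$ and stops short of $x$. It cannot contain $p$, because all letters between $w$ and $b$ are older than $w$, which is older than $\beta$. Hence $\pi^*$ folds both $a$ and $c$ to $(p,z)$, a contradiction.
- *The gap $a$ receives $\bot$.* Then $r$ is left of $b$. Since $\pi^*$ folds $b$ to a link later than $(p,z)$, the letter $z$ is newer than everything between it and $b$. Letters between $w$ and $r$ are older than $r$, so $z$ is not among them, and it lies in the core of $(\rho,\pi)$. The overlap of $\rho^*$ therefore contains $z$. Then $\pi^*$ does not fold $a$ to $\bot$, a contradiction.

This proves the claim. Let $W$ be the word containing $y^*$ at its birth. Take the longest common factor of $W$ and $\sigma$ that ends at $y^*$, and let $a',d'$ be its end gaps.

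Every active arc is a factor of $W$. Its descent folds $a',b,c,d'$ in $W$ just as the ghost folds $a,b,c,d$ in $\sigma$. Conversely, a descent that is active for these four gaps of $W$ defines a ghost whose core lies in the common factor, and that ghost is active in $\sigma$. The bound for descents, applied to $W$, completes the proof. ∎

### 4.5 Computing the value

**Lemma 12.** $\operatorname{val}(\omega)\ge\operatorname{val}(\omega')-2|J|$.

*Proof.* By (4), a nonzero term of $\eta$ has one of four types:

| Type | Folds | Term | Item |
|---|---|---|---|
| 1 | $(\top,f,\bot)$ | $+\gamma_\pi(f)$ | descent |
| 2 | $(\top,\bot,f)$ | $-\gamma_\pi(f)$ | descent |
| 3 | $(f,\bot,\top)$ | $+\gamma_\pi(f)$ | ghost |
| 4 | $(\bot,f,\top)$ | $-\gamma_\pi(f)$ | ghost |

**Joins.** In a join $ApB$, no link passes over $p$ or ends at $p$. So the only contributing descents start at $p$ and have type 1 in $\eta(p,B)$. They sum to the term of $\omega'$ for the corresponding join of $J$, if there is one.

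The arc of a contributing ghost would contain letters on both sides of the middle gap, and hence $p$. This forces $y=p$ and the term $\eta(A,pB)$. But then the arc has just been born inside $ApB$, so the ghost is not an item.

**Splits.** Consider a split of $AxB$. The type 1 terms sum to the terms of $\omega'$ for the corresponding splits of $J$. The split at the right edge out of $x$ comes from $\eta(x,B)$, and the others come from $\eta(A,xB)$.

Type 3 does not occur. It would require the part of $\rho$ from $w$ to $y$ to be alive and to lie in the word being evaluated. By Lemma 10, all of $\rho$ would then lie in that word.

Let $\Pi$ be the right spine of $A$, and let $e_1,\dots,e_k$ be its new edges, from the top. These are the links of $\Pi$ broken by $xB$. Let $\mathcal P$ be the set of subdescents of $\Pi$ containing a new edge. All of them are real in $J$, as are their heads and tails.

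The type 2 terms come from those $\pi\in\mathcal P$ whose first node is newer than all of $xB$. When the newest letter of $AxB$ is in $A$, these are exactly the $\pi$ containing $e_1$, and each contributes $-\gamma_\pi(e_1)$. Otherwise there are none.

The remaining $\pi\in\mathcal P$ correspond to the ghosts whose arc dies in this split, with $x$ at or left of $r$. Say that a split destroys first the gap to the left of its letter and then the gap to the right. Each of these ghosts contributes exactly one type 4 term, now or later, when the first interior gap of its core is destroyed. Every type 4 term arises in this way. We attribute it to the split that kills its arc.

Assign a gap of $xB$ to $e_j$ if the newest letter of $xB$ before that gap lies, in age, between the endpoints of $e_j$. The interior gaps of a ghost's core are exactly those assigned to its new edges. Rank the $e_j$ by the earliest destruction of an assigned gap, except that $e_1$ comes first if the newest letter of $AxB$ is in $A$. The type 2 and type 4 terms attributed to this split then total
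$$-\sum_{\pi\in\mathcal P}\gamma_\pi(\text{first-ranked new edge of }\pi).$$

The $k$ joins of $J$ contribute the same expression to $\operatorname{val}(\omega')$, with the edges ranked newest first. Each ranking defines a BST on $e_1,\dots,e_k$, with the rest of $\Pi$ lying in its empty slots. The sum is the potential of that tree, in the sense of Lemma 4. The two trees are at most $2k$ rotations apart, so the sums differ by at most $2k$. Summing over all splits proves the lemma, and with it Theorem 2. ∎

## 5 Selecting Shortcuts

### 5.1 Why shortcuts suffice

We need a version of finger search trees [GMPR77] that lives in the BST model.

**Lemma 13.** *For $0<\alpha\le1/2$, every instance has an online solution with spines at most $3$ and cost*
$$O\Bigl(\alpha^{-3}\Bigl(|I|+\sum_{\text{splits}}\min(|A|,|B|)^\alpha\Bigr)\Bigr).$$

*Proof.* Each word has a counter for every level $j\ge0$. To *reset* level $j$, zero its counter and choose its *dividers*. These are the $4^j$-th letters from the two ends if the length is at least $4^{j+1}$, and there are none otherwise. Dividers sit at the top of the tree, with level $j$ at depths $2j$ and $2j+1$. The factors between dividers are stored in AVL trees, which can be split and joined by touching logarithmically many nodes [Knu98].

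Consider an operation with $a=\min(|A|,|B|)$. Counters pass between the combined word and the longer part, and each increases by $a+1$. Let $j$ be the highest level whose counter has reached $4^j/2$. Reset levels $0,\dots,j$. In a split, also reset all levels of the shorter part.

The dividers of each level $i$ stay within $4^i/2$ of their intended positions. A level with dividers has word length above $3.5\cdot4^i$, and one without has word length below $4.5\cdot4^i$. So the operation concerns only the $O(4^j)$ letters outside the dividers of level $j+1$, or a whole word of that size. It takes $O(j+1)$ AVL operations, at total cost $O((j+1)^2)$.

Charge this cost to the operations that raised counter $j$ since its last reset. An operation is charged at most
$$\sum_j O\bigl((j+1)^2\min(1,(a+1)/4^j)\bigr)=O(\log^3(a+2))=O\bigl(\alpha^{-3}(1+a^\alpha)\bigr).$$

It remains to bound the sum of $a^\alpha$ over joins. The potential $\sum_W|W|^\alpha$ rises by at most $a^\alpha$ in a split. By concavity, it rises by at most $1+(2^\alpha-2)a^\alpha\le1-a^\alpha/2$ in a join. Hence $\sum_{\text{joins}}a^\alpha\le2|I|+2\sum_{\text{splits}}a^\alpha$. ∎

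**Corollary 14.** *An online shortcut scheme of width at most $F$ and $\alpha$-length $\Lambda$ gives an online solution with spines at most $F+3$ and cost $O(F|I|+\alpha^{-3}(|I|+\Lambda))$.*

*Proof.* Keep the shortcuts at the top of each tree, and touch all of them in every operation. The segments form an instance whose joins are the retirements. Serve it by Lemma 13. ∎

### 5.2 Following the pivots

We now prove Theorem 3. For a node $v$ in a recency tree of $I$, let $s(v)$ count the letters and $t(v)$ the shortcuts in its subtree. Both quantities are nonincreasing over time and along downward paths. Set
$$h=\bigl\lceil(2/\alpha)\log(F^2\alpha^{-4})\bigr\rceil.$$

Our ***tests*** are $s(v)\ge2^i$ for $0\le i\le h$, and $t(v)\ge2^i$ for $0\le i\le\lfloor\log F\rfloor+1$. There are $Q=O(\alpha^{-1}\log(F/\alpha))$ of them. A ***drop*** occurs when a node stops passing a test, so there are at most $Q|I|$ drops.

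The *positions* of a supernode are its top end, its edges, and its bottom end. For each test, the passing nodes form a prefix of the supernode. The position after that prefix is the test's ***pivot***. When $I$ splits, we perform the splits of $J$, then update the pivots, and then perform the joins of $J$.

**The scheme.** After each join of $J$, keep one nearest shortcut for each pivot of the resulting supernode, and retire the rest. This rule is online and has width at most $2Q+1$.

**A potential.** Let $\Psi$ be the sum, over all pivots, of the distance to the nearest shortcut or end. A drop moves one pivot by one position, so it raises $\Psi$ by at most one. Joins and retirements do not raise $\Psi$, since the new edge starts as a shortcut and nearest shortcuts are kept. Splits do not raise it either: each pivot stays in one part, and its counterpart in the other part is at an end. So the decreases of $\Psi$ total at most $Q|I|$.

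Suppose $J$ splits at an edge $e$ within distance $\delta$ of some pivot. Afterward, that pivot is within $\delta$ of an end. By the triangle inequality,

$$\operatorname{dist}(e)\le2\delta+(\text{decrease of }\Psi\text{ in this split}).\tag{5}$$

**Finding a nearby pivot.** Let the split at $e=(p,v)$ be caused by a split of $I$ at $x$. If $p=x$, or if $v$ has no right child, then $\operatorname{dist}(e)=0$. Otherwise, let $v'$ be the right child of $v$, and let $V$ be the nodes of the supernode above $v$. Every node of $V$ loses the subtree of $v'$. Use the first of the following cases that applies.

1. Suppose $t(v')\ge1$, say $2^{i-1}\le t(v')<2^i$. Use the test $t\ge2^i$, which $v'$ fails. Each node of $V$ that also fails it now drops below $2^{i-1}$.
2. Suppose $s(v')<2^h$. Argue in the same way with $s$.
3. Suppose $t(v)\ge1$. The pivot of the test $t\ge1$ is adjacent to $e$.
4. Otherwise, let $\ell$ be the number of letters left of $x$ in its segment, and use the test $t\ge1$. The nodes of $V$ that fail it have their subtrees inside this segment. There are at most $\ell$ of them, and afterward each has size at most $\ell$. If $\ell<2^h$, each of them drops below size $2^h$.

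With one exception, $\delta$ is thus at most one more than the number of drops in $V$, and different splits use different drops. The exception is case 4 with $\ell\ge2^h$. We call such a split ***exceptional***, and define its ***size*** to be $\min(\ell,s(v'))\ge2^h$.

The size of an exceptional split is at most $\operatorname{dist}(x)$. Moreover, $\operatorname{dist}(e)\le s(v')$ and $\delta\le\ell$. So by (5), $\operatorname{dist}(e)$ is at most twice the size plus the decrease of $\Psi$. The $(\alpha/2)$-length of our scheme is therefore at most

$$O(|J|+Q|I|)+\sum_{\text{exceptional splits}}(2\cdot\text{size})^{\alpha/2}.\tag{6}$$

### 5.3 Counting exceptional splits

**Lemma 15.** *For $\lambda\ge1$, there are $O(F^2\alpha^{-3}N\lambda^{-\alpha})$ exceptional splits of size at least $\lambda$.*

*Proof.* For the analysis only, sample each letter of $I$ independently with probability $1/\lambda$. A *block* is a factor of a segment that runs from a sampled letter up to, but excluding, the next sampled letter. The blocks of each segment form a word. These words evolve as an instance $K$: a retirement creates at most two blocks, and a split of $I$ destroys at most two.

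For a split at $x$, let $Y$ count the sampled letters on the shorter side of $x$ in its segment. The split destroys a block only if $x$ is sampled or $Y\ge1$. The resulting splits of $K$ have a side with at most $Y$ blocks. By Jensen's inequality, $\mathbb E Y^\alpha\le(\operatorname{dist}(x)/\lambda)^\alpha$. Thus $\mathbb E|K|=O(FN\lambda^{-\alpha})$, and Lemma 13 serves $K$ at expected cost $O(\alpha^{-3}FN\lambda^{-\alpha})$.

**Few blocks change sides.** Rank blocks by their newest letters, and define recency trees and $\nu$ on $K$ using this ranking. Consider a join caused by retiring $f$. Its value of $\nu$ is at most one plus twice the number of ancestors to the right of the new block.

Such an ancestor either contains $f$ or has a newest letter whose subtree in $I$ contains $f$. That subtree has at most $F$ shortcuts and never gains any. Hence $\sum_{\text{joins}}\nu=O(F|K|)$. By Lemmas 4 and 5, the sum of $\nu+1$ over all operations of $K$ has expectation $O(F^2\alpha^{-3}N\lambda^{-\alpha})$.

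An operation changes the side on which a node hangs only for the root, the children of the letter operated on, and the nodes where the path to that letter turns. So the same bound holds for the expected number of times that a block becomes a left child.

**Charging exceptional splits.** Suppose one split at $x$ causes $q\ge1$ exceptional splits of size at least $\lambda$. Then $\operatorname{dist}(x)\ge\lambda$, which happens at most $FN\lambda^{-\alpha}$ times. Let $v_1,\dots,v_q$ be the lower endpoints of the $q$ edges, from the top. Each $v_{i+1}$ lies in the left subtree of $v_i$. Call $v_i$ a *hit* if its right subtree contains a sampled letter, which has probability at least $1/2$.

Take a hit $v$ that has another hit above it and another below it. Its subtree has sampled letters between $x$ and $v$ and to the right of $v$. So $v$ is the newest letter of a block right of $x$. The same holds for the hit above it. After the split, no newer letter lies left of $v$, while a newer block lies to the right. So the block of $v$ is a left child, and we charge that block. The expected number of charges is at least $q/2-2$.

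Before this block is charged again, $v$ must become the right child of a letter not yet born. This requires $v$ to be separated from the nearest newer letter now on its right. Just after that separation, $v$ has no newer letter to its right, so its block is not a left child. Each charge therefore corresponds to a distinct occasion on which a block becomes a left child. Taking expectations proves the lemma. ∎

Group the exceptional splits by size, in powers of two. The last sum in (6) is at most
$$\sum_{i\ge h}O\bigl(F^2\alpha^{-3}N\,2^{-i\alpha/2}\bigr)=O\bigl(F^2\alpha^{-4}N\,2^{-h\alpha/2}\bigr)=O(N).$$
So (6) is $O(QN)$, which proves Theorem 3. ∎

## 6 Assembling the Matryoshka Tree

*Proof of Theorem 1.* Encode $X$ as an instance $I_0$. First build one word with a letter for each key. Represent each search by a split at the requested letter, followed by a join whose new letter stands for the same key. At the end, split off all letters from left to right.

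Following an optimal BST gives a solution of cost $O(\mathrm{OPT}(X)+n)$. By Lemma 4,
$$|I_0|+\|I_0\|=O(\mathrm{OPT}(X)+n).$$

Let $L_0=n$ and $L_{j+1}=\max(2,\log L_j)$. Let $k\le\log^*n$ be the first index with $L_k=2$. Form a binary hierarchy of depth $k$, with root $I_0$, in which the children of $I$ are $R(I)$ and $L(I)$. By Theorem 2, every instance in the hierarchy has at most
$$N=2^{O(k)}(\mathrm{OPT}(X)+n)$$
letters.

Set $\alpha_j=2^{-j-1}$ and $F_j=c\,8^jL_j$, for a large constant $c$. We claim that each instance at depth $j$ has an online shortcut scheme of width at most $F_j$ and $\alpha_j$-length at most $F_jN$. At depth $0$, never retire a shortcut. The inductive step is Theorem 3, because
$$O\bigl(\alpha_j^{-1}\log(F_j/\alpha_j)\bigr)=O\bigl(2^j(\log c+j+1+\log L_j)\bigr)\le F_{j+1}$$
when $c$ is large enough.

At depth $k$, both $F_k$ and $1/\alpha_k$ are $2^{O(k)}$. Corollary 14 gives each instance there an online solution with spines $2^{O(k)}$ and cost $2^{O(k)}N$. Combine these solutions upward using Lemma 6. The hierarchy has fewer than $2^{k+1}$ instances, so the resulting solution for $I_0$ costs $2^{O(k)}N$.

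A split and the following join together form a legal BST search. Converting the given initial tree costs at most $n$ during the first search, and the final splits need not be performed. Every choice is deterministic, takes polynomial time, and depends only on $n$ and the searches so far. The total cost is $2^{O(\log^*n)}(\mathrm{OPT}(X)+n)$. ∎
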